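# Scattering for the defocusing NLS on $\mathbb R^d\times M$ from the mass-critical to the energy-critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness and scattering in $H^1$ for the defocusing nonlinear Schrödinger equation on $\mathbb R^d\times M$. The result holds for every $d\ge1$, every closed manifold $M$ of dimension one or two, and every power from the mass-critical exponent of $\mathbb R^d$ to the energy-critical exponent of $\mathbb R^d\times M$, endpoints included. For tori this completes the range predicted by Hani and Pausader.

## 1. Introduction

Let $M$ be a smooth closed Riemannian manifold of dimension $m\geq 1$. Put $X=\mathbb R^d_x\times M_y$ and $n=d+m$. We study
$$i\partial_tu+\Delta u=F(u):=|u|^\alpha u.\tag{NLS}$$
A heuristic of Hani and Pausader [HP], restated by Cheng, Guo and Zhao [CGZ], predicts that for $M=\mathbb T^m$ all $H^1$ solutions scatter when
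$$\frac4d\le\alpha\le\frac4{n-2},\qquad \alpha<\infty.\tag{1.1}$$
This range is empty for $m\ge3$. For $m=2$ it is the single exponent $4/d$, which is both mass-critical and energy-critical.

**Previous results.** Tzvetkov and Visciglia [TV2] proved scattering on $\mathbb R^d\times\mathbb T$ in the interior of (1.1). At the endpoints, large-data scattering was known, to our knowledge, only for tori and in the six cases where $F$ is a polynomial:

| Space | $\alpha$ | Reference |
|---|---|---|
| $\mathbb R\times\mathbb T$ | 4 | [CGZ] |
| $\mathbb R\times\mathbb T^2$ | 4 | [HP] with [CGZ] |
| $\mathbb R^2\times\mathbb T$ | 2 | [CGYZ] with [YZ1] |
| $\mathbb R^2\times\mathbb T^2$ | 2 | [Z1] with [YZ2] |
| $\mathbb R^2\times\mathbb T$ | 4 | [Z2] |
| $\mathbb R^3\times\mathbb T$ | 2 | [Z2] |

Luo [L] proved small-data critical scattering on $\mathbb R^d\times\mathbb T^m$ for $\alpha>4/d$. He poses the general large-data energy-critical problem, and notes that for $m=2$ even small-data scattering and the definition of a resonant system are missing. For curved $M$, Deng, Zhang and Zhao [DZZ] list the cubic equation on $\mathbb R^2\times\mathbb S^2$ among the most difficult cases where small-data well-posedness is open.

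**New results.** We prove the prediction in the whole range (1.1), with no assumption on the geometry of $M$. Put
$$q=2+\tfrac4d,\qquad r=\tfrac{\alpha(d+2)}2\ge q .$$

**Theorem 1.** *Let $d\ge1$ and $m\in\{1,2\}$, and assume (1.1). For every $u_0\in H^1(X)$, (NLS) has a unique solution $u\in C(\mathbb R;H^1)\cap L^r_{t,\rm loc}L^r_xL^\infty_y$ with $u(0)=u_0$. It depends continuously on $u_0$ and satisfies*
$$\|u\|_{L^r_{t,x}L^\infty_y(\mathbb R\times X)}\le C(\|u_0\|_{H^1}).$$
*There are $u_\pm\in H^1(X)$ with $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.*

The new cases are:

- $\mathbb R^d\times\mathbb T$ at the mass-critical exponent for $d\ge3$, and at the energy-critical exponent for $d\ge4$;
- $\mathbb R^d\times\mathbb T^2$ for $d\ge3$;
- $\mathbb R^d\times M$ for an arbitrary closed surface and all $d\ge1$.

When $\alpha=4/d$, large scales are governed by the resonant equation
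$$i\partial_tv+\Delta_xv=\mathcal F(v),\qquad \mathcal F(a)=\lim_{T\to\infty}\frac1T\int_0^Te^{-is\Delta_y}F(e^{is\Delta_y}a)\,ds.\tag{R}$$

**Theorem 2.** *Let $d\ge1$, $m\in\{1,2\}$ and $\alpha=4/d$. Every solution of (R) with data $v_0\in L^2_xH^1_y$ is global, satisfies $\|v\|_{L^q_{t,x}H^1_y}\le C(\|v_0\|_{L^2_xH^1_y})$, and scatters in $L^2_xH^1_y$.*

Theorem 2 contains the resonant-system theorems of [CGZ, YZ1, YZ2]. For $y$-independent data it is Dodson's defocusing theorem [D]. We use none of these results. A different recent proof of the two-dimensional Euclidean theorem, with an extension to Hamiltonian systems, is given in [N].

**Method and credit.** The proof has three main steps.

1. A scale-critical $L^r_{t,x}L^\infty_y$ Strichartz estimate (§3) makes the local theory elementary.
2. Instead of perturbation theory, we count weak limits of the nonlinear solutions (§§5–6). The use of such limits is inspired by [BG] and by Kwak [K]. The minimal-counterexample scheme comes from [KM, TVZ], and averaging by almost periodicity appears in [BCM].
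3. We exclude minimal solutions of (R) by Dodson's plan: a long-time estimate, then a truncated interaction Morawetz inequality (§§7–8). Our long-time estimate compares the solution with its own translates. It uses a bilinear virial argument in the spirit of [PV, D, IT] and the commutator identity of Constantin, E and Titi [CET].

## 2. Notation and quoted results

On $I\times X$ put
$$S(I)=L^r_{t,x}L^\infty_y,\qquad W(I)=L^q_{t,x}L^2_y,\qquad W'(I)=L^{q'}_{t,x}L^2_y .$$
We pass to subsequences without comment. The *free wave matching $u$ at time $a$* is the linear solution equal to $u$ at time $a$, or asymptotic to $u$ if $a=\pm\infty$.

**(A) Euclidean linear estimates.** We use the Strichartz estimates on $\mathbb R^d$, including the endpoint $L^2_tL_x^{2d/(d-2)}$ for $d\ge3$ [KT]. We also use local smoothing [KPV]: for a ball $B$ of radius $R$,
$$\|e^{it\Delta_x}f\|_{L^2(\mathbb R\times B)}\lesssim R^{1/2}\|f\|_{\dot H^{-1/2}}.$$
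These estimates hold for Hilbert-valued functions, hence on $X$ with an innermost norm $H^s_y$ [TV1]. By the Christ–Kiselev lemma [CK], a Banach-valued integral operator bounded from $L^{p_1}_t$ to $L^{p_2}_t$, with $p_1<p_2$, stays bounded when restricted to $s<t$.

**(B) Estimates on $M$** [BGT, §2]. Let $\chi\in C_c^\infty(\mathbb R)$ and $N\ge1$. The kernel of $\chi(-\Delta_y/N^2)$ is $O_A(N^m\langle N\operatorname{dist}(y,y')\rangle^{-A})$ for every $A$. The kernel of $e^{it\Delta_y}\chi(-\Delta_y/N^2)$ is $O(N^m)$ for all $t$, and $O(|t|^{-m/2})$ for $|t|\le c/N$. When $m=2$, $TT^*$ and Young's inequality then give
$$\|e^{it\Delta_y}\chi(-\Delta_y/N^2)a\|_{L^q(I;L^\infty)}\lesssim N^{1-2/q}\|a\|_2\qquad(|I|\le c/N).\tag{2.1}$$

**(C) Profile decomposition.** Let $\mathsf G$ be the group of maps
$$(Tv)(t,x)=e^{i\theta}\lambda^{d/2}e^{-i\lambda\xi\cdot x-i\lambda^2|\xi|^2t}\,v(t_0+\lambda^2t,\ x_0+\lambda x+2\lambda^2t\xi).$$
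It preserves $L^q_{t,x}$ and acts unitarily on free $L^2$ waves. A sequence leaving every compact subset of $\mathsf G$ tends weakly to zero.

A *frame* is a sequence $T_k\in\mathsf G$, with parameters $(\lambda_k,\xi_k,t_k,x_k)$ and $\theta=0$. Along a subsequence, two frames are either *equivalent* ($T_k'T_k^{-1}$ converges) or *orthogonal* (it leaves every compact set).

By [MV, CaK, BV], scalar free waves $\ell_k$ of $L^2$ norm at most $A$ decompose as $\sum_{j\le J}(T_k^j)^{-1}\Phi^j+\rho_k^J$. Here $T_k^j\ell_k\rightharpoonup\Phi^j$, $\sum_j\|\Phi^j(0)\|_2^2\le A^2$, products of distinct profiles tend to $0$ in $L^{q/2}$, and $\lim_J\limsup_k\|\rho^J_k\|_{L^q}=0$.

Suppose $\|\ell_k\|_{L^q(I_k\times\mathbb R^d)}\ge\eta$, and let $\tilde I^j$ be the limit of $(\lambda_k^j)^{-2}(I_k-t^j_k)$. Then
$$\eta^q\le\sum_j\|\Phi^j\|^q_{L^q(\tilde I^j\times\mathbb R^d)}\lesssim A^2\sup_j\|\Phi^j\|_{L^q(\tilde I^j\times\mathbb R^d)}^{q-2}.$$
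So some profile has norm at least $c(A,\eta)$ on its limit interval. After a fixed time shift of its frame, $0$ is interior to that interval.

**(D) The Euclidean energy-critical theorem** [CKSTT, RV, V]. Let $n\ge3$, $\alpha=4/(n-2)$ and $Z(I)=L^{2(n+2)/(n-2)}(I\times\mathbb R^n)$. Every solution $U\in C(I;\dot H^1)\cap Z_{\rm loc}$ of (NLS) on $\mathbb R^n$ satisfies $\|U\|_{Z(I)}\le C(\|\nabla U(t_0)\|_2)$.

## 3. A critical Strichartz estimate

**Proposition 3.1.** (a) *We have $\|e^{it\Delta}f\|_{S(\mathbb R)}\lesssim\|f\|_{H^1}$.*

(b) *Suppose $\|f_k\|_{H^1}\le A$, $\|e^{it\Delta}f_k\|_{S(I_k)}\ge\eta$ and $\|e^{it\Delta}f_k\|_{W(I_k)}\to0$. Then $\alpha=4/(n-2)$. Moreover there are $\varepsilon=\varepsilon(A,\eta)>0$, $N_k\to\infty$, $t_k\in I_k$ and $z_k\in X$ such that, for large $k$,*
$$N_k^2|I_k|\ge\varepsilon,\qquad\int_{B(z_k,1/(\varepsilon N_k))}|e^{it_k\Delta}f_k|\ge\varepsilon N_k^{-(n+2)/2}.\tag{3.1}$$

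*Proof.* Fix a real $\chi\in C_c^\infty((-4,4))$ equal to $1$ on $[0,1]$. For dyadic $N\ge1$ put
$$\Pi_N=\chi(-\Delta_x/N^2)\chi(-\Delta_y/N^2),\qquad P_1=\Pi_1,\qquad P_N=\Pi_N-\Pi_{N/2}.$$
Let $g_N(t,x)=\|e^{it\Delta}P_Nf\|_{L^\infty_y}$ and $c_N=N\|P_Nf\|_2$, so that $\sum c_N^2\lesssim\|f\|_{H^1}^2$. The Bernstein and Strichartz inequalities give
$$\|g_N\|_{L^r}\lesssim N^{\frac{n-2}2-\frac2\alpha}c_N,\qquad\|g_N\|_{L^r(I\times\mathbb R^d)}\le C_N\|e^{it\Delta}f\|_{W(I)}^{q/r}\|f\|_2^{1-q/r}.\tag{3.2}$$
If $\alpha<4/(n-2)$, this proves (a) and shows that the hypotheses of (b) cannot hold.

Assume from now on that $\alpha=4/(n-2)$. Put $\nu=\frac{n-2}2=\frac{d+2}r$, fix $p\in(2+\frac4n,q)$, and let $\kappa=\frac{d+2}p-\nu>0$. We claim that for some $\delta>0$,
$$g_N=A_N+B_N,\quad A_N,B_N\ge0,\quad\|A_N\|_{L^r}\lesssim N^{-\delta}c_N,\quad\|B_N\|_{L^p}\lesssim N^{-\kappa}c_N.\tag{3.3}$$

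Let $\mathcal A(t)=e^{it\Delta}\Pi_N^2$ and $\tau=c/N$. The kernel of $\mathcal A(t)$ is a product. By (B),
$$\|\mathcal A(t)\|_{L^2_xL^1_y\to L^2_xL^\infty_y}\lesssim N^m,\qquad\|\mathcal A(t)\|_{L^1\to L^\infty}\lesssim\begin{cases}N^n\langle N^2t\rangle^{-n/2},&|t|\le\tau,\\N^m|t|^{-d/2},&|t|>\tau.\end{cases}\tag{3.4}$$
Split the operator $\Psi\mapsto\int\mathcal A(t-s)\Psi(s)\,ds$ into a near part $|t-s|\le\tau$ and a far part.

*Near part.* Put $\theta=1-2/p$. By interpolation, $\mathcal A(t):L_x^{p'}L_y^1\to L_x^pL_y^\infty$ has norm $O(N^{m+d\theta}\langle N^2t\rangle^{-n\theta/2})$. This function lies in $L_t^{p/2}$ because $p>2+4/n$. By Young's inequality, the near part maps $L^{p'}_{t,x}L^1_y$ to $L^p_{t,x}L^\infty_y$ with norm $O(N^{2-2\kappa})$.

*Far part, $m=1$.* Here $\mathcal A(t):L_x^{r'}L^1_y\to L^r_xL^\infty_y$ has norm $O(N|t|^{-1/2-2/r})$. So the far part maps $L^{r'}_{t,x}L^1_y$ to $S$ with norm $O(N^{3/2})$.

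*Far part, $m=2$.* Now $r=q$. Let $I$ be a subset of an interval of length $\tau$, with $|t|\gtrsim R\tau$ on $I$. Apply (2.1) to $a=\chi(-\Delta_y/N^2)\delta_{y'}$, whose $L^2$ norm is $O(N)$. With Minkowski's inequality this gives
$$\|\mathcal A(t)\psi\|_{L^q_t(I)L^\infty_{x,y}}\lesssim(R\tau)^{-d/2}N^{2-2/q}\|\psi\|_{L^1}.$$
By (3.4) we also have $\|\mathcal A(t)\psi\|_{L^q_t(I)L^2_xL^\infty_y}\lesssim N^{2-1/q}\|\psi\|_{L^2_xL^1_y}$. Interpolating with $\theta=1-2/q$,
$$\|\mathcal A(t)\psi\|_{S(I)}\lesssim(R\tau)^{-2/q}N^{2-(1+\theta)/q}\|\psi\|_{L^{q'}_xL^1_y}.$$
Partition time into consecutive intervals $I_j$ of length $\tau$. Integrating in $s\in I_l$ costs $\tau^{1/q}$ by Hölder. Hence the far part maps $L^{q'}_{t,x}L^1_y(I_l)$ to $S(I_j)$ with norm $O(\langle j-l\rangle^{-2/q}N^{2-\theta/q})$. The discrete Hardy–Littlewood–Sobolev inequality gives the global bound $O(N^{2-\theta/q})$.

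In both cases, $TT^*$ yields
$$|\langle e^{it\Delta}\Pi_Nf,\Psi\rangle|\lesssim N\|f\|_2\big(N^{-\delta}\|\Psi\|_{L^{r'}_{t,x}L^1_y}+N^{-\kappa}\|\Psi\|_{L^{p'}_{t,x}L^1_y}\big).$$
Since $P_N=\Pi_{2N}P_N$ and $(L^{r'}\cap L^{p'})^*=L^r+L^p$, this proves (3.3).

*Summation.* Let $\mathcal D$ be a set of frequencies with $g_N\le\beta N^\nu$ on $I\times\mathbb R^d$. Put $B^*=\sup_NN^\kappa B_N$. Since $p>2$, we have $\|B^*\|_p\lesssim\|f\|_{H^1}$. As in Hedberg's proof of the Sobolev inequality,
$$\sum_{N\in\mathcal D}B_N\le\sum_N\min(\beta N^\nu,N^{-\kappa}B^*)\lesssim\beta^{1-p/r}(B^*)^{p/r}.$$
Therefore
$$\Big\|\sum_{N\in\mathcal D}B_N\Big\|_{L^r(I\times\mathbb R^d)}\lesssim\beta^{1-p/r}\|f\|_{H^1}^{p/r}.\tag{3.5}$$
By Bernstein, $\beta=C\|f\|_{H^1}$ works for all frequencies. This proves (a).

For (b), use (3.2) to choose $N_k^0\to\infty$ so slowly that the frequencies $N\le N_k^0$ contribute $o(1)$ to the $S(I_k)$ norm. The terms $A_N$ with $N>N^0_k$ also contribute $o(1)$. By Bernstein, $\|g_N\|_{L^r(I_k\times\mathbb R^d)}\lesssim(N^2|I_k|)^{1/r}A$, so the frequencies with $N^2|I_k|<\varepsilon$ contribute $O(\varepsilon^{1/r}A)$.

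By (3.5), one of the remaining frequencies satisfies $|P_{N_k}e^{it_k\Delta}f_k(z_k)|\ge c(A,\eta)N_k^\nu$ at some point of $I_k\times X$. Now (3.1) follows from the kernel bound in (B). The tail of the kernel is controlled by Hölder and $H^1\subset L^{2n/(n-2)}$. ∎

## 4. The resonant equation and local theory

Put $\mathcal F_s(a)=e^{-is\Delta_y}F(e^{is\Delta_y}a)$. Fix $\sigma<1$ so close to $1$ that $H^\sigma(M)\subset L^{2\alpha+2}$ and
$$\|e^{is\Delta_y}a\|_{L^q([0,1];L^\infty)}\lesssim\|a\|_{H^\sigma}.\tag{4.1}$$
For $m=1$ this is Sobolev embedding. For $m=2$ it follows by summing (2.1). Uniformly in $s$,
$$\|\mathcal F_s(a)-\mathcal F_s(b)\|_2\lesssim(\|a\|_{H^\sigma}+\|b\|_{H^\sigma})^\alpha\|a-b\|_{H^\sigma}.\tag{4.2}$$

Let $\alpha=4/d$. Since $\Delta_y$ has discrete spectrum, $s\mapsto\mathcal F_s(a)$ is almost periodic in $L^2(M)$ for $a\in H^\sigma$. Its mean $\mathcal F(a)$ therefore exists, uniformly in the position of the averaging interval. It satisfies (4.2) and $\mathcal F(\zeta a)=|\zeta|^\alpha\zeta\mathcal F(a)$ for $\zeta\in\mathbb C$. Averaging with (4.1) gives
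$$\|\mathcal F(a)\|_{H^1}\lesssim\|a\|_{H^\sigma}^\alpha\|a\|_{H^1},\tag{4.3}$$
$$\|\mathcal F(a)-\mathcal F(b)\|_{\mathcal H}\lesssim(\|a\|_{H^1}+\|b\|_{H^1})^\alpha\|a-b\|_{\mathcal H}.\tag{4.4}$$
Here (4.4) holds with $\mathcal H=L^2(M)$ for all $d$. It also holds with $\mathcal H=H^1(M)$ for $d\le2$, when $F$ is a polynomial.

The function $G(a)=\langle\mathcal F(a),a\rangle_{L^2}$ is the mean of $\|e^{is\Delta_y}a\|_{\alpha+2}^{\alpha+2}$. It is nonnegative and convex, with derivative $(\alpha+2)\operatorname{Re}\langle\mathcal F(a),\cdot\rangle$. Moreover,
$$\operatorname{Im}\langle\mathcal F(a),a\rangle_{L^2}=\operatorname{Im}\langle\mathcal F(a),a\rangle_{H^1}=0.\tag{4.5}$$
For the second identity, differentiate $G(e^{is\Delta_y}a)=G(a)$ for smooth $a$, and approximate using (4.3) and (4.4).

If $\alpha>4/d$ we *define* $\mathcal F=0$, so that (R) is linear. In either case (R) is invariant under $\mathsf G$ and under time reversal.

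For (NLS) put $\mathcal E(u)=\|u\|_{H^1}^2+\frac2{\alpha+2}\|u\|_{\alpha+2}^{\alpha+2}$. For (R), the data space is $L^2_xH^1_y$, we put $\mathcal E(v)=\|v\|^2_{L^2_xH^1_y}$, and $S$ means $L^q_{t,x}H^1_y$. A *solution* is continuous in the data space and has finite $S$ norm on compact intervals. In the next lemma, $\nabla$ means $\nabla_y$ for (R).

**Lemma 4.1.** *The following hold for both equations.*

1. *Each datum has a unique maximal solution. It depends continuously on the datum and conserves $\mathcal E$ and the $L^2$ norm. Data in a compact set have a common existence interval on which the $S$ norm is at most $1$.*
2. *Suppose $\mathcal E(u)\le E$ and $\|u\|_{S(I)}\le B$. Then $u,\nabla u$ are bounded in $W(I)$, and the nonlinearity and its gradient are bounded in $W'(I)$, by $C(E,B)$. The solution extends past finite endpoints of $I$ and scatters at infinite ones. The free wave $\ell$ matching $u$ at either endpoint satisfies $\|\ell\|_{W(I)}\sim_B\|u\|_{W(I)}$.*
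3. *If $\alpha=4/d$, a solution of (R) with data in $H^1(X)$ stays in $H^1(X)$ and conserves*
$$H(v)=\|\nabla_xv\|_2^2+\tfrac2{\alpha+2}\int G(v)\,dx\ \lesssim_{\mathcal E(v)}\ \|\nabla_xv\|_2^2 .$$

*Proof.* Hölder's inequality gives
$$\|F(u)-F(\tilde u)\|_{W'}\lesssim(\|u\|_S+\|\tilde u\|_S)^\alpha\|u-\tilde u\|_W,\qquad\|\nabla F(u)\|_{W'}\lesssim\|u\|_S^\alpha\|\nabla u\|_W .$$
The corresponding bounds for $\mathcal F$ follow from (4.3) and (4.4). By (A), Proposition 3.1(a) and Christ–Kiselev, the Duhamel map on a short interval preserves a small ball for the norm $\|u\|_S+\|u\|_W+\|\nabla u\|_W$. It is a contraction in the $W$ metric, in which the ball is complete. This gives existence, uniqueness and $L^2$ continuity of the flow. Part 2 follows by splitting $I$ into intervals of small $S$ norm.

The quadratic conservation laws follow from gauge invariance and (4.5). Persistence of $\nabla_xv$ follows from (4.4) applied to difference quotients.

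For the Hamiltonians we regularize, as in [O]. Let $p=2\alpha+2$. Since $\frac n2-\frac{n+2}p\le1$, an $H^1(X)$ solution lies in $L^p_{t,x}H_y^{m/2-m/p}$ locally in time, so its nonlinearity lies in $L^2_{t,x,y}$. Differentiate the Hamiltonian of $\Pi_Nu$. The commutator $\Pi_NF(u)-F(\Pi_Nu)$ tends to $0$ in $L^2_{t,x,y}$, its gradient tends weakly to $0$ in $W'$, and $\nabla\Pi_Nu\to\nabla u$ in $W$. Hence the errors vanish. The same argument applies to $\mathcal F$, with $\nabla_x$.

Conservation of $\mathcal E$ upgrades $L^2$ continuity of the flow to continuity in the data space. Finally, $\int G(v)\,dx\lesssim\|\nabla_xv\|_2^2\|v\|^\alpha_{L^2_xH^1_y}$ follows from $H^1(X)\subset L^{\alpha+2}$ by rescaling $x$. ∎

## 5. Small scales: $W$ controls $S$

**Proposition 5.1.** *For either equation, $\mathcal E(u)\le E$ and $\|u\|_{W(I)}\le B$ imply $\|u\|_{S(I)}\le C(E,B)$.*

*Proof.* By subdivision it suffices to prove this for one small $B=B(E)$. For (R), (4.3) and interpolation give
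$$\|v\|_S\lesssim E^{1/2}+\|v\|_W^{\alpha(1-\sigma)}\|v\|_S^{1+\alpha\sigma},$$
and a continuity argument concludes.

Suppose the claim fails for (NLS). Then for every integer $J$ there are solutions $u_k$ on $I_k=[0,b_k]$ with
$$\mathcal E(u_k)\le E,\qquad\|u_k\|_{W(I_k)}\to0,\qquad\|u_k\|_{S(I_k)}^r=J .$$
We show that $J\le C(E)$. Below, $c$ and $C$ depend on $E$ but not on $J$.

**Step 1: finding $J$ bubbles.** Split $I_k$ into $J$ intervals of unit $S$ norm. Split each further into $R$ intervals on which $F(u_k)$ and $\nabla F(u_k)$ have $W'$ norm at most $CR^{-1/q'}$. On each of these, replace $u_k$ by the free wave matching it at the left endpoint. Over one unit interval, the total error in $S$ is at most $CR^{1/r-1/q'}$. This is below $\frac12$ for a suitable $R=R(E)$.

We obtain non-overlapping intervals $I^j_k$, $1\le j\le J$, whose free waves $\ell_k^j$ satisfy $\|\ell^j_k\|_{S(I^j_k)}\ge c$. By Lemma 4.1(2), $\|\ell^j_k\|_{W(I^j_k)}\to0$. Proposition 3.1(b) gives $\alpha=4/(n-2)$ and parameters $(N^j_k,t^j_k,z^j_k)$ satisfying (3.1).

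**Step 2: Euclidean limits.** Fix $j$ and drop it from the notation. The $M$-components of $z_k$ converge, and we use fixed normal coordinates at their limit. Extend $u_k$ by free waves outside $I_k$, and put
$$R_ku(t,z)=N_k^{-(n-2)/2}u(t_k+N_k^{-2}t,\ z_k+N_k^{-1}z).$$
The rescaled metrics converge smoothly to the Euclidean one. Also $R_ku_k$ is bounded in $L^\infty_tH^1_{\rm loc}\cap W_t^{1,\infty}H^{-1}_{\rm loc}$. Thus $R_ku_k\to U$ in $C_{\rm loc}(\mathbb R;L^2_{\rm loc}(\mathbb R^n))$, with $\|U(t)\|^2_{\dot H^1}\le E$ and
$$(i\partial_t+\Delta)U=1_{\tilde I}F(U),$$
where $\tilde I$ is the limit of the rescaled $I_k$.

The norms $\|u\|_S$ and $\|\nabla u\|_W$ are scale invariant, so their bounds pass to $U$, with $y\in\mathbb R^m$. Hence $\nabla F(U)\in W'(\tilde I)$. By Strichartz and Christ–Kiselev, $U\in C\dot H^1\cap Z$ and $U$ scatters. Now (D) gives a bound independent of $J$:
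$$\|U\|_{Z(\tilde I)}\le C.\tag{5.1}$$

Let $a_k\in[0,t_k]$ with $N_k^2(a_k-t_k)\to a\in[-\infty,0]$, and let $\ell_k$ match $u_k$ at $a_k$. As above, $R_k\ell_k\to e^{it\Delta}\phi$ for some $\phi\in\dot H^1$. We claim that
$$e^{it\Delta}\phi\text{ is the free wave matching }U\text{ at time }a.\tag{5.2}$$
This is clear if $a$ is finite, so let $a=-\infty$. For $\psi\in C_c^\infty(\mathbb R^n)$ define $\psi_k(z_k+z/N_k)=N_k^{n/2}\psi(z)$. Dispersion in $x$ alone gives
$$\|e^{it\Delta}\psi_k\|_{L^q_xL^2_y}\lesssim_\psi N_k^{2/q}\langle N_k^2t\rangle^{-2/q},\qquad\|\psi_k\|_{L^{q'}_xL^2_y}\lesssim_\psi N_k^{-2/q}.\tag{5.3}$$
Write $\partial=\partial_{x_1}$, and let $\ell^T_k$ match $u_k$ at time $t_k-TN_k^{-2}$. Duhamel's formula and (5.3) give
$$|\langle\partial(\ell_k^T-\ell_k)(t_k),\psi_k\rangle|\lesssim_\psi T^{-1/q}\|\partial F(u_k)\|_{W'(I_k)}\lesssim_{\psi,E,J}T^{-1/q}.$$
Let $k\to\infty$ and then $T\to\infty$. The backward scattering state $\phi_-$ of $U$ satisfies $\partial\phi_-=\partial\phi$. Both functions lie in $L^{2n/(n-2)}$, so they are equal. This proves (5.2).

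**Step 3: lower bounds.** Let $e^{it\Delta}\phi^j$ be the limit of $\ell^j_k$, and $\tilde I^j$ the limit of $I_k^j$, in the $j$th coordinates. By (3.1), $|\tilde I^j|\ge c$ and $\|\phi^j\|_{L^1(B(0,C))}\ge c$. The closure of $\tilde I^j$ contains $0$. We use the inequalities
$$\|e^{it\Delta}\phi-\phi\|_2\lesssim|t|^{1/2}\|\nabla\phi\|_2,\qquad\|\phi\|_{2n/(n-2)}\lesssim\|\partial\phi\|_2^{1/n}\|\nabla\phi\|_2^{1-1/n}.$$
The second is Sobolev's inequality after rescaling $x_1$. They give $\|e^{it\Delta}\phi^j\|_{Z(\tilde I^j)}\ge c$ and $\|\partial\phi^j\|_2\ge c$.

By (5.1), (5.2) and Strichartz,
$$\|e^{it\Delta}\phi^j\|_{Z(\tilde I^j)}\le\|U^j\|_{Z(\tilde I^j)}+C\|U^j\|^\alpha_{Z(\tilde I^j)},$$
and so
$$\|U^j\|_{Z(\tilde I^j)}\ge c.\tag{5.4}$$
Next, $\partial U^j$ solves a real-linear Schrödinger equation with potentials bounded by $C$ in $L_{t,z}^{(n+2)/2}$. Its $L^2$ norms at any two times are therefore comparable. Apply (5.2) with $a_k=0$. The limit $e^{it\Delta}\phi^j_0$ of $e^{it\Delta}u_k(0)$ in the $j$th coordinates then satisfies
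$$\|\partial\phi_0^j\|_2\ge c.\tag{5.5}$$

**Step 4: counting.** Call $j$ and $l$ equivalent if
$$|\log(N^j_k/N_k^l)|+(N^j_k)^2|t^j_k-t^l_k|+N_k^j\operatorname{dist}(z^j_k,z^l_k)$$
stays bounded. Otherwise we may assume that it tends to infinity. Equivalent indices have the same limit $U$ up to scaling and translation, and their limit intervals do not overlap. By (5.1) and (5.4), each class has at most $C$ members.

For one $j$ in each class, use (5.5) to choose $\psi^j\in C_c^\infty$ with $\|\psi^j\|_2=1$ and $|\langle\partial\phi^j_0,\psi^j\rangle|\ge c$. Put $\Psi^j_k=e^{-it_k^j\Delta}\psi^j_k$. Then $\|\Psi_k^j\|_2\to1$ and $\lim_k|\langle\partial u_k(0),\Psi^j_k\rangle|\ge c$. These functions are asymptotically orthogonal:

- If the scales separate, use Plancherel in $x$.
- If the scales are comparable and the rescaled times separate, use (5.3).
- Otherwise the rescaled centers separate. For a Lipschitz cutoff $\beta\geq0$, the local mass identity gives $|\frac d{dt}\|\beta e^{it\Delta}\psi^j_k\|_2|\lesssim\|\nabla\beta\|_\infty N^j_k$. So the inner product is $O(N^j_k|t^j_k-t_k^l|/\operatorname{dist}(z_k^j,z_k^l))=o(1)$.

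By Bessel's inequality there are at most $C$ classes. Thus $J\le C(E)$, a contradiction. ∎

Since $H^1(X)\subset L^q_xL^2_y$, the $W$ norm of a solution of (NLS) is finite on bounded intervals. Hence **all solutions of (NLS) are global**.

## 6. Minimal counterexamples

We identify a solution $u$ of (NLS) with $v=e^{-it\Delta_y}u$, which solves $(i\partial_t+\Delta_x)v=\mathcal F_t(v)$. It has the same $W$ norm, and we assign it the value $\mathcal E(u)$. Free waves now refer to $e^{it\Delta_x}$.

For (R), every frame is *admissible*. For (NLS), a frame is admissible if $\lambda_k\to\infty$, or if $(\lambda_k,\xi_k)\equiv(1,0)$. We call the latter a *unit frame*.

**Lemma 6.1.** *Let $v_k$ solve one of the two equations on $I_k$, with $\limsup\mathcal E(v_k)\le E$ and bounded $W(I_k)$ norms. Let $T_k$ be admissible, and suppose $\lambda_k^{-2}(I_k-t_k)$ converges to an interval with interior $\tilde I\ni0$. Then, along a subsequence, $T_kv_k(t)\rightharpoonup U(t)$ in $L^2_xH^1_y$ for all $t\in\tilde I$, and the following hold.*

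1. *For a unit frame of (NLS), $U$ is a solution of (NLS), up to a fixed unitary function of $\Delta_y$. In all other cases $U$ solves (R). In every case $\mathcal E(U)\le E$.*
2. *Let $a_k\in I_k$ with $\lambda_k^{-2}(a_k-t_k)\to a\in[-\infty,0]$, and let $\ell_k$ match $v_k$ at $a_k$. Then $T_k\ell_k$ converges weakly to the free wave matching $U$ at $a$.*

*Proof.* The function $\tilde v_k=T_kv_k$ solves $(i\partial_t+\Delta_x)\tilde v_k=f_k$, where
$$f_k=\mathcal F(\tilde v_k)\qquad\text{or}\qquad f_k=\lambda_k^{2-d\alpha/2}\mathcal F_{t_k+\lambda_k^2t}(\tilde v_k).$$
Extend $f_k$ by zero. By Proposition 5.1, Lemma 4.1 and scaling, it is bounded in $L^{q'}_{t,x}H^1_y$. Take weak limits of $\tilde v_k(0)$ and of $f_k$, and call the latter $f$. Duhamel's formula gives the weak convergence for every $t$, part 2, and $U\in CL^2_xH^1_y\cap L^q_{t,x}H^1_y$. It remains to identify $f$.

High $x$-frequencies of $\tilde v_k$ are uniformly small in $L^2_{\rm loc}$ by local smoothing. High $y$-frequencies are small by the $H^1_y$ bound. The remaining part is bounded and converges pointwise. So $\tilde v_k\to U$ in $L^2_{\rm loc}$. By interpolation, the convergence holds in $L^p_{\rm loc}(dt\,dx;H^\sigma_y)$ for $p<q$, and almost everywhere. There are three cases.

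*A unit frame of (NLS).* A diagonal argument makes $e^{-it_k\Delta_y}$ converge strongly to a unitary $\Theta$. Then $f=\Theta\mathcal F_t(\Theta^{-1}U)$ by (4.2). Thus $e^{it\Delta_y}\Theta^{-1}U$, which is the weak limit of $u_k(t_k+\cdot,x_k+\cdot)$, solves (NLS). It inherits the $H^1$, $S$ and gradient bounds.

*$\lambda_k\to\infty$ and $\alpha>4/d$.* Then $f_k\to0$ almost everywhere, so $f=0$.

*The remaining cases with $\alpha=4/d$.* Since $\alpha+1<q$, (4.2) lets us replace $\tilde v_k$ first by $U$, and then by a step function of $(t,x)$. The error in $f_k$ is small in $L^1_{\rm loc}L^2_y$. For a step function, the weak limit of $\mathcal F_{t_k+\lambda_k^2t}$ is $\mathcal F$ by the definition of the mean. So $f=\mathcal F(U)$.

The bound on $\mathcal E(U)$ follows from weak lower semicontinuity. ∎

**Lemma 6.2.** *Suppose $\limsup\mathcal E(v_k)\le E$ and $\|v_k\|_{W([0,b_k])}\to\infty$. Then there is an admissible frame, with $t_k\ge0$ and $\|v_k\|_{W([0,t_k])}$ bounded, whose limit $U$ has infinite $W$ norm forward in time.*

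*Proof.* Let $I_k^1,I^2_k,\dots$ be consecutive intervals of unit $W$ norm, starting at $0$. Let $\ell^j_k$ match $v_k$ at the left endpoint of $I^j_k$. Proposition 5.1 and Lemma 4.1(2) give $\|\ell_k^j\|_{W(I^j_k)}\ge c(E)$.

By the $H^1_y$ bound, one of the first $C(E)$ eigenfunction coefficients of $\ell^j_k$ has $L^q$ norm at least $c(E)$ on $I_k^j$. Applying (C) to it gives a frame $T^j_k$. The weak limit of $T^j_k\ell^j_k$ has $W$ norm at least $c(E)$ on the limit interval $\tilde I^j$.

For (NLS), boundedness in $H^1_x$ and nonvanishing of this limit exclude $\lambda_k\to0$. They also exclude $|\xi_k|\to\infty$ when $\lambda_k\sim1$. So the frame is equivalent to an admissible one.

By a diagonal argument, apply Lemma 6.1 in every frame $T^j$ on $I_k^1\cup\dots\cup I_k^J$, for all $J\ge j$. This gives limits $U^j$. Lemmas 6.1(2) and 4.1(2), with mass conservation, imply
$$\|U^j\|_{W(\tilde I^j)}\ge c(E),\qquad\|U^j(t)\|_2\ge c(E).$$
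By Lemma 6.1(2) with $a_k=0$, the weak limit of $T^j_k\ell^1_k$ also has $L^2$ norm at least $c(E)$.

Bessel's inequality now bounds the number of pairwise orthogonal frames. Hence some equivalence class is infinite. Its limit has $W$ norm at least $c(E)$ on infinitely many non-overlapping forward intervals. ∎

Let $\Lambda_{\rm R}(E)$ and $\Lambda_{\rm NLS}(E)$ be the suprema of the $W$ norms of solutions with $\mathcal E\le E$. By Proposition 5.1 and Lemma 4.1, Theorems 1 and 2 follow once these are finite for all $E$.

A *spatial symmetry* is a map $gf(x)=N^{d/2}e^{ix\cdot\xi}f(N(x-x_0))$.

**Proposition 6.3.** (a) *If $\Lambda_{\rm R}$ is not always finite, (R) has a nonzero solution whose maximal forward orbit is precompact in $L^2_xH^1_y$ modulo spatial symmetries.*

(b) *If $\Lambda_{\rm R}$ is always finite and $\Lambda_{\rm NLS}$ is not, (NLS) has a nonzero solution whose forward orbit is precompact in $H^1$ modulo translations in $x$.*

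*Proof.* Let $E_c=\inf\{E:\Lambda(E)=\infty\}$ for the equation in question. In case (b), a limit with infinite $W$ norm must come from a unit frame. So in both cases Lemma 6.2 gives a solution $v$ of the same equation on $[0,T^*)$, with infinite $W$ norm and $\mathcal E(v)=E_c$.

Let $s_k\uparrow T^*$, and let $v_k$ be the time translate of this solution by $s_k$. Apply Lemma 6.2 again. By minimality, the limit satisfies $\mathcal E(U)=E_c$. Hence the weak convergence in Lemma 6.1 is strong. Put $a=-\lim t_k/\lambda_k^2$.

Suppose $a=-\infty$. Then $U$ scatters backward, so for very negative $T$ the free wave matching $U$ at $T$ is arbitrarily small in $W((-\infty,T])$. By strong convergence, the same holds for $T_kv_k$. By Proposition 5.1 and Lemma 4.1(2), the $W$ norm of $T_kv_k$ before time $T$ can never reach $1$. This contradicts $\|v\|_{W([0,s_k])}\to\infty$.

So $a$ is finite. By Lemma 6.1(2), the transformed data $v_k(0)$ converge weakly to $U(a)$. Since $\mathcal E(U)=E_c$, they converge strongly. ∎

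**Normal form in case (a).** Normalize $v(t)$ by a symmetry $g(t)$ that maximizes $\|\int e^{-|x|^2}g^{-1}v(t)\,dx\|_{L^2(M)}$ up to a factor $2$. These suprema are bounded below, by precompactness. Since divergent symmetries tend weakly to zero, $v(t)\in g(t)\mathcal K$ for a compact, phase-invariant set $\mathcal K\not\ni0$. For the same reason, the scale $N(t)$ of $g(t)$ is locally bounded.

We may assume $N(t)\le1$. Indeed, if $N$ is unbounded, choose $s_k$ with $N(s_k)\to\infty$ and $N\le2N(s_k)$ on $[0,s_k]$. Let $f$ be a limit of $g(s_k)^{-1}v(s_k)$. By continuous dependence, at every negative time in its lifespan the solution with data $f$ lies in $g\mathcal K$ for some $g$ of scale at most $2$. Now reverse time and rescale.

By Lemma 4.1, solutions with data in $\mathcal K$ exist on a fixed interval $[0,c_0]$, have $S$ norm at most $1$ there, and stay in a compact set $\mathcal K'$. Put $t_0=0$, let $(N_j,\xi_j,x_j)$ be the parameters of $g(t_j)$, and set $t_{j+1}=t_j+c_0N_j^{-2}$. Then $t_j\to\infty$. On $I_j=[t_j,t_{j+1}]$,
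$$v(t,x)=N_j^{d/2}e^{ix\cdot\xi_j}f_t\big(N_j(x-x_j-2\xi_j(t-t_j))\big),\qquad f_t\in\mathcal K',\tag{6.1}$$
and
$$N_j\le1,\qquad\|v\|_{S(I_j)}\le1,\qquad|\xi_{j+1}-\xi_j|\lesssim N_j.\tag{6.2}$$
The last bound comes from comparing the two representations of $v(t_{j+1})$.

## 7. A long-time estimate for differences

Let $\alpha=4/d$, and let $v$ solve (R) and satisfy (6.1) and (6.2). Constants may depend on $v$. In §§7–8, $\Delta$ and $\nabla$ act in $x$ only.

In this section functions take values in
$$\mathcal H=H^1(M)\ \text{ if }d\le2,\qquad\mathcal H=L^2(M)\ \text{ if }d\ge3,$$
with norm $|\cdot|$. Put $V(t,x)=\|v(t,x)\|_{H^1(M)}^{4/d}$. For a weight $\gamma$ write $\gamma^z(t,x)=\gamma(t,x+z)$.

Let $\xi(t)$ be the piecewise linear function with $\xi(t_j)=\xi_j$. Define
$$\tau_hv=e^{-ih\cdot\xi(t)}v(t,x+h),\qquad\delta_h=\tau_h-1,\qquad\nabla_\xi=\nabla-i\xi(t).$$
By compactness there is a bounded nondecreasing function $\omega$, with $\omega(0+)=0$, such that
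$$\|\delta_hv(t)\|_2\le\omega(N_j|h|)\qquad(t\in I_j).\tag{7.1}$$

A *block* $I$ is a finite union of consecutive $I_j$. Put $K=K(I)=\sum_{I_j\subset I}N_j$, so that $\int_I|\xi'|\lesssim K$. On $I\times\mathbb R^d$ define
$$[\phi]_\gamma=\sup_z\|\gamma^z\phi\|_{L^2_{t,x}},\qquad\|\phi\|_{Y}=\|\phi\|_{L^\infty_tL^2_x}+\|\phi\|_{L^q_{t,x}}+[\phi]_{\sqrt V}.$$
When $d\ge3$ we add $\|\phi\|_{L^2_tL_x^{2d/(d-2)}}$ to this norm. The norm is translation invariant, monotone in $|\phi|$, and finite for $v$.

**Proposition 7.1.** *For every block $I$ and every $h\in\mathbb R^d$,*
$$\|\delta_hv\|_{Y(I)}\lesssim\inf_{t\in I}\|\delta_hv(t)\|_2+K|h| .$$

### Preliminaries

By (4.4), $\phi=\delta_hv$ satisfies
$$(i\partial_t+\Delta)\phi=f+f',\qquad|f|\lesssim(V+V^h)|\phi|,\qquad\|f'\|_{L^1_tL^2_x}\lesssim K|h|,\tag{7.2}$$
where $f'=(h\cdot\xi')\tau_hv$. For a single $I_j$, the proposition follows from (6.2) and Strichartz.

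Put $D_I(L)=\sup_{|h|\le1/L}\|\delta_hv\|_{Y(I)}$. Since the $\tau_h$ form a group,
$$\|\delta_zv\|_Y\le(1+L|z|)D_I(L).\tag{7.3}$$
Fix a Schwartz function $\varphi\ge0$ with integral $1$ and Fourier support in the unit ball. Let
$$\varphi_L=L^d\varphi(L\,\cdot),\qquad P=\int\varphi_L(z)\tau_z\,dz,\qquad w=Pv.$$
Then $w$ has Fourier support in $B(\xi(t),L)$, and
$$(i\partial_t+\Delta)w=P\mathcal F(v)+e,\qquad\|e\|_{L^1_tL^2_x}\lesssim K/L.\tag{7.4}$$
We have $w-v=\int\varphi_L\,\delta_zv\,dz$ and $\nabla_\xi w=-\int\nabla\varphi_L\,\delta_zv\,dz$. Hence
$$\|v-w\|_Y+L^{-1}\|\nabla_\xi w\|_Y\lesssim D_I(L).\tag{7.5}$$

For the inner product of either $\mathcal H$ or $L^2(M)$, direct expansion gives the commutator identity
$$\langle P\mathcal F(v),w\rangle=\int\varphi_L(z)\langle\mathcal F(\tau_zv),\tau_zv\rangle\,dz-\mathcal R,\tag{7.6}$$
where
$$\mathcal R=\frac12\iint\varphi_L(z)\varphi_L(z')\big\langle\mathcal F(\tau_zv)-\mathcal F(\tau_{z'}v),\ \delta_zv-\delta_{z'}v\big\rangle\,dz\,dz'.$$
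The integral in (7.6) is real by (4.5). By (4.4) and (7.3),
$$\|\mathcal R\|_{L^1(I\times\mathbb R^d)}\lesssim D_I(L)^2.\tag{7.7}$$

**Lemma 7.2.** *There are $\eta\in(0,1)$ and $C_0$ with the following property. If $L\ge K$ and $D_I(L)\le\eta$, then for all $h$ and all $t_*\in I$,*
$$\|\delta_hv\|_{Y(I)}\le C_0\big(\|\delta_hv(t_*)\|_2+K|h|+\eta L|h|\big).$$

*Proof.* After a Galilean transformation, $|\xi(t)|\lesssim L$ on $I$. Let $A$ be large, and let $Q$ be a standard smooth multiplier equal to $0$ for $|\zeta|\le AL$ and to $1$ for $|\zeta|\ge2AL$. Put $\phi=\delta_hv$.

**Low frequencies.** Write $(1-Q)v=\int\beta(z)v(x+z)\,dz$, where $\beta$ is a Schwartz kernel at scale $1/(AL)$. Then
$$\nabla_\xi(1-Q)v=-\int\nabla_z\big(\beta(z)e^{iz\cdot\xi(t)}\big)\,\delta_zv\,dz.$$
By (7.3) this has $Y$ norm $O(AL\eta)$. Since $\delta_h=\int_0^1\tau_{sh}\,h\cdot\nabla_\xi\,ds$, we get $\|(1-Q)\phi\|_Y\lesssim A\eta L|h|$. It remains to prove, for suitable fixed $A$ and $\eta$,
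$$\|\phi\|_Y\lesssim\|\phi(t_*)\|_2+K|h|+\|(1-Q)\phi\|_Y.\tag{7.8}$$

**The case $d\ge3$.** Since $V\in L^\infty_tL_x^{d/2}$, the endpoint Strichartz estimate and (7.2) give
$$\|\phi\|_Y\lesssim\|\phi(t_*)\|_2+K|h|+[\phi]_{\sqrt V}.$$
Let $\varepsilon>0$. By (6.1), on $I_j$ we have
$$V\le C_\varepsilon N_j^2\,1_{\{|x-x_j-2\xi_j(t-t_j)|\le C_\varepsilon/N_j\}}+V_2,\qquad\|V_2\|_{L^\infty_tL_x^{d/2}}\le\varepsilon .$$
On $I_j$ we also have $\|f\|_{L^{q'}}\lesssim\|\phi\|_Y$, and $Q\phi$ has frequencies $|\zeta-\xi_j|\ge AL/2$. Apply local smoothing in the frame moving with velocity $2\xi_j$, together with Christ–Kiselev. The first part of $V$ then contributes at most $C'_\varepsilon\frac{N_j}{AL}(\|\phi\|_Y+K|h|)^2$ to $[Q\phi]^2_{\sqrt V}$. Summing in $j$, and using Hölder for $V_2$,
$$[Q\phi]_{\sqrt V}^2\lesssim(\varepsilon+C'_\varepsilon/A)(\|\phi\|_Y+K|h|)^2 .$$
Choosing $\varepsilon$ small and then $A$ large proves (7.8).

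**The case $d\le2$.** Put $\gamma=|w|^{2/d}$ and $\gamma_1=|v-w|^{2/d}$. Then $\sqrt V\lesssim\gamma+\gamma_1$, and (7.5) gives $\|\gamma_1\|_{L^{d+2}_{t,x}}\lesssim\eta^{2/d}$.

Let $\psi$ have Fourier support in $B(\zeta_0,\varepsilon_0\Omega)$, where $\Omega=|\zeta_0|\ge AL/2$ and $\varepsilon_0$ is a small absolute constant. Suppose $(i\partial_t+\Delta)\psi=p$. We claim that
$$[\psi]_\gamma^2\lesssim\frac L\Omega\,\Xi,\qquad\Xi:=\|\psi(t_*)\|_2^2+\|\langle p,\psi\rangle\|_{L^1_{t,x}}.\tag{7.9}$$

Rotate so that $\zeta_0=\Omega e_1$. Put
$$\rho_\psi(t,x_1)=\int|\psi|^2dx_2,\qquad j_\psi(t,x_1)=2\int\operatorname{Im}\langle\partial_1\psi,\psi\rangle\,dx_2,$$
omitting the integrals if $d=1$. Define $\rho_w$ and $j_w$ in the same way.

The source $\partial_t\rho_\psi+\partial_1j_\psi$ has $L^1$ norm at most $2\Xi$. In particular $\|\psi\|^2_{L^\infty_tL^2_x}\lesssim\Xi$. By (7.4), (7.6) and (7.7), the source $\partial_t\rho_w+\partial_1j_w$ has $L^1$ norm $O(\eta^2+K/L)=O(1)$. Differentiating $\iint_{s>s'}\rho_\psi(s)\rho^z_w(s')\,ds\,ds'$ in time therefore gives
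$$\int_I\!\int\big(j_\psi\rho_w^z-\rho_\psi j^z_w\big)\,ds\,dt\lesssim\Xi\qquad\text{for all }z\in\mathbb R.$$

By the Fourier supports, $\partial_1\psi=i\Omega\psi+\kappa*\psi$ and $\partial_1w=\kappa'*w$. These are convolutions in $x_1$, with $\|\kappa\|_1\lesssim\varepsilon_0\Omega$ and $\|\kappa'\|_1\lesssim L$. Thus
$$|j_\psi-2\Omega\rho_\psi|\le2\rho_\psi^{1/2}\,\big(|\kappa|*\rho_\psi^{1/2}\big),\qquad|j_w|\le2\rho_w^{1/2}\,\big(|\kappa'|*\rho_w^{1/2}\big).$$
Let $B=\sup_z\int_I\int\rho_\psi\rho^z_w$. It is finite because $\rho_w\lesssim L$ and $I$ is compact. Cauchy–Schwarz gives
$$2\Omega B\le C(\varepsilon_0\Omega+L)B+C\Xi,$$
so $B\lesssim\Xi/\Omega$. Bernstein's inequality gives $\gamma^2\lesssim L\rho_w$ for both $d=1$ and $d=2$. This proves (7.9).

Now decompose $Q$ into smooth multipliers $Q'$ supported in such balls. There are boundedly many at each dyadic scale $\Omega$, and their kernels are uniformly bounded in $L^1$. Let $\mathcal I$ be the Duhamel operator starting at $t_*$. Apply (7.9) first with $p=0$. Then apply it with $\psi(t_*)=0$ and $p=Q'(\gamma^zg)$, in which case $\Xi\lesssim\|g\|_2[\psi]_\gamma$. Summing over $Q'$ gives
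$$[Qe^{it\Delta}\phi_0]_\gamma\lesssim A^{-1/2}\|\phi_0\|_2,\qquad[Q\mathcal I(\gamma^zg)]_\gamma\lesssim A^{-1}\|g\|_{L^2_{t,x}}.$$
By duality and Christ–Kiselev, the first bound also gives
$$\|Q\mathcal I(\gamma^zg)\|_{L_t^\infty L_x^2\cap L_{t,x}^q}\lesssim A^{-1/2}\|g\|_{L^2_{t,x}},\qquad[Q\mathcal Ig]_\gamma\lesssim\|g\|_{L_{t,x}^{q'}+L_t^1L_x^2}.$$

By (7.2) and Hölder, we can write $f=\gamma g_1+\gamma^hg_2+g_3$, with
$$\|g_1\|_2+\|g_2\|_2\lesssim\|\phi\|_Y,\qquad\|g_3\|_{q'}\lesssim\eta^{2/d}\|\phi\|_Y.$$
Since $[\,\cdot\,]_{\sqrt V}\lesssim[\,\cdot\,]_\gamma+\|\cdot\|_{L^q}$, we conclude that
$$\|Q\phi\|_Y\lesssim\|\phi(t_*)\|_2+K|h|+(A^{-1/2}+\eta^{2/d})\|\phi\|_Y.$$
This proves (7.8) for large $A$ and small $\eta$. ∎

*Proof of Proposition 7.1.* By Lemma 7.2, it suffices to find $\Gamma\ge1$ such that $D_I(\Gamma K(I))\le\eta$ for every block. We induct on the number of intervals in $I$. For a single interval, the bound holds for large $\Gamma$ by (7.1).

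Let $R\ge2$ be an integer. Split $I$ greedily into blocks $I'$, each of which is a single interval or has $K(I')\le K/R$. Any two consecutive blocks have total weight greater than $K/R$, so there are at most $2R+1$ blocks.

Let $|h|\le1/(\Gamma K)$. On each block $I'$ that is not a single interval, the induction hypothesis lets us apply Lemma 7.2 with $L=\Gamma K(I')$. Thus every $I'$ satisfies
$$\|\delta_hv\|_{Y(I')}\le C\big(\omega(1/\Gamma)+1/\Gamma+\eta/R\big),$$
with $C$ independent of $R$ and $\Gamma$. All time exponents in $Y$ are at least $2$, so
$$\|\delta_hv\|_{Y(I)}\le C'R^{1/2}\big(\omega(1/\Gamma)+1/\Gamma\big)+C'R^{-1/2}\eta .$$
Choose $R$ and then $\Gamma$ so that the right side is at most $\eta$. Neither choice depends on $I$, so the induction closes. ∎

## 8. The Morawetz estimate and the end of the proof

In this section $|\cdot|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(M)$. Keep $w=Pv$, $e$ and $\mathcal R$ from §7. Put $\rho=|w|^2$ and $\mu=\sup_{t\in I}\|\nabla_\xi w(t)\|_2$.

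**Lemma 8.1.** *We have*
$$\int_I\big\||\nabla|^{\frac{3-d}2}\rho\big\|_2^2\,dt\lesssim\mu\big(1+\|\mathcal R\|_{L^1}+\|e\|_{L^1_tL^2_x}\big)+\big\|\langle P\mathcal F(v)-\mathcal F(w),\nabla_\xi w\rangle\big\|_{L^1}.\tag{8.1}$$

*Proof.* We follow the interaction Morawetz computation of [CKSTT, PV]. The function $w$ is smooth in $x$. Let $f=P\mathcal F(v)+e$ and $p=\operatorname{Im}\langle\nabla w,w\rangle$. Then
$$\partial_t\rho+2\operatorname{div}p=s,\qquad\partial_tp_j=-2\partial_l\operatorname{Re}\langle\partial_jw,\partial_lw\rangle+\tfrac12\partial_j\Delta\rho+b_j,$$
where
$$s=2\operatorname{Im}\langle f,w\rangle,\qquad b=2\operatorname{Re}\langle f,\nabla w\rangle-\nabla\operatorname{Re}\langle f,w\rangle .$$
Let $a(x)=|x|$ and $\mathcal M=\iint\nabla a(x-x')\cdot p(x)\rho(x')\,dx\,dx'$. With primes denoting evaluation at $x'$,
$$\frac{d\mathcal M}{dt}=2\iint a_{jl}\big(\operatorname{Re}\langle\partial_jw,\partial_lw\rangle\rho'-p_jp'_l\big)+c_d\big\||\nabla|^{\frac{3-d}2}\rho\big\|_2^2+\iint\nabla a\cdot(b\rho'+ps'),$$
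where $c_d>0$. The first term is nonnegative, by convexity of $a$, symmetrization in $x,x'$, and Cauchy–Schwarz.

Replacing $\nabla w$ by $\nabla_\xi w$ changes $p$ to $p-\xi\rho$ and $b$ to $b-\xi s$. Since $\nabla a$ is odd, this changes neither $\mathcal M$ nor the last integral. We make this replacement. Then $\|p\|_{L^1_x}+|\mathcal M|\lesssim\mu$. By (7.6), $\|s\|_{L^1}\lesssim\|\mathcal R\|_{L^1}+\|e\|_{L^1_tL^2_x}$. This controls the term $ps'$.

Next,
$$b=2\operatorname{Re}\langle P\mathcal F(v)-\mathcal F(w)+e,\nabla_\xi w\rangle-\nabla\pi,\qquad\pi=\operatorname{Re}\langle f,w\rangle-\tfrac2{\alpha+2}G(w).$$
The contribution of the first part is bounded by the right side of (8.1). The second part contributes $\int\pi\,(\Delta a*\rho)$, and $0\le\Delta a*\rho\le\|\nabla\rho\|_1\lesssim\mu$.

Jensen's inequality gives $0\le G(w)\le\int\varphi_L(z)G(\tau_zv)\,dz$. So (7.6) yields $\pi\ge-|\mathcal R|-|e||w|$. Integrating over $I$ proves the lemma. ∎

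### Proof of Theorem 2

Suppose $\Lambda_{\rm R}$ is not always finite. By §6 there is a nonzero solution $v$ satisfying (6.1) and (6.2).

**Case 1: $\sum N_j<\infty$.** Then $N_j\to0$ and $\xi_j$ converges. After a Galilean transformation, $\xi_j\to0$. Apply Proposition 7.1 on $[t_j,t_l]$ and let $l\to\infty$. The infimum tends to zero by (7.1), so
$$\|\delta_hv(t_j)\|_2\lesssim|h|\sum_{i\ge j}N_i .$$
Hence $v(t_j)\in H^1(X)$ and $\|\nabla_xv(t_j)\|_2\to0$. By Lemma 4.1(3), $H(v)=0$. Thus $v=0$, a contradiction.

**Case 2: $\sum N_j=\infty$.** Fix $\varepsilon\in(0,1)$. Take $I=[0,t_l]$ and $L=K/\varepsilon$, and let $l\to\infty$, so that $K\to\infty$. Since $N_j\le1$, Proposition 7.1 and (7.1) give
$$D_I(L)\lesssim\varepsilon+o(1),\qquad\mu=o(L),\qquad\|v-w\|_{L^\infty_tL^2_x}=o(1).$$

Put $V_w=\|w\|_{H^1(M)}^{4/d}$. By (4.4),
$$|P\mathcal F(v)-\mathcal F(w)|\lesssim\int\varphi_L(z)(V^z+V_w)\,|\tau_zv-w|\,dz .$$
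We have $[\phi]_{\sqrt{V_w}}\lesssim\|\phi\|_Y$. This follows from Jensen's inequality if $d\le2$, and from Hölder's inequality if $d\ge3$. By (7.3) and (7.5), the last term in (8.1) is therefore $O(LD_I(L)^2)$. Together with (7.4) and (7.7), this bounds the right side of (8.1) by $C\varepsilon K+o(K)$, with $C$ independent of $\varepsilon$.

On the other hand, (6.1) implies that for $t\in I_j$ the Fourier transform of $|v(t)|^2$ has modulus at least $c$ on $\{|\zeta|\le cN_j\}$. Since $\|\rho-|v|^2\|_{L^\infty_tL^1_x}=o(1)$, the same holds for $\rho$. So the left side of (8.1) is at least
$$c\sum_{j<l}|I_j|N_j^3=c\,c_0K .$$
For small $\varepsilon$ this is a contradiction.

Hence $\Lambda_{\rm R}(E)<\infty$ for all $E$. Theorem 2 follows from Proposition 5.1 and Lemma 4.1. ∎

### Proof of Theorem 1

The function $\Lambda_{\rm R}$ is always finite: by Theorem 2 if $\alpha=4/d$, and by Strichartz if $\alpha>4/d$. Suppose $\Lambda_{\rm NLS}$ is not. Let $u$ be the solution from Proposition 6.3(b). It is global by §5.

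The identity (7.6) and the proof of Lemma 8.1 apply to $v=e^{-it\Delta_y}u$. In them we replace $\mathcal F$ by $\mathcal F_t$ and $G(a)$ by $\|e^{it\Delta_y}a\|_{\alpha+2}^{\alpha+2}$, and take $\xi=0$ and $e=0$. No time derivative of $G$ occurs in that proof.

Fix $I=[0,T]$ and let $L\to\infty$. Then $\mu\le\mathcal E(u)^{1/2}$. By Lemma 4.1, $\mathcal R\to0$ in $L^1$, $PF(u)-F(Pu)\to0$ in $W'$, and $\nabla_xPu$ is bounded in $W$. Fatou's lemma gives
$$\int_0^T\Big\||\nabla_x|^{\frac{3-d}2}\,\|u(t,x,\cdot)\|^2_{L^2(M)}\Big\|_{L^2_x}^2\,dt\le C(\mathcal E(u))$$
for all $T$. As in Case 2, precompactness modulo translations bounds the integrand below by a positive constant. This is impossible for large $T$.

Thus $\Lambda_{\rm NLS}(E)<\infty$ for all $E$. Proposition 5.1 gives the bound in $S(\mathbb R)$, and Lemma 4.1 gives uniqueness, continuous dependence and scattering. ∎

## References

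- [BCM] N. Ben Abdallah, F. Castella, F. Méhats, J. Differential Equations 245 (2008).
- [BG] H. Bahouri, P. Gérard, Amer. J. Math. 121 (1999).
- [BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).
- [BV] P. Bégout, A. Vargas, Trans. Amer. Math. Soc. 359 (2007).
- [CaK] R. Carles, S. Keraani, Trans. Amer. Math. Soc. 359 (2007).
- [CET] P. Constantin, W. E, E. Titi, Comm. Math. Phys. 165 (1994).
- [CGYZ] X. Cheng, Z. Guo, K. Yang, L. Zhao, Rev. Mat. Iberoam. 36 (2020).
- [CGZ] X. Cheng, Z. Guo, Z. Zhao, *On scattering for the defocusing quintic nonlinear Schrödinger equation on the two-dimensional cylinder*, SIAM J. Math. Anal. 52 (2020).
- [CK] M. Christ, A. Kiselev, J. Funct. Anal. 179 (2001).
- [CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Ann. of Math. 167 (2008).
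- [D] B. Dodson, J. Amer. Math. Soc. 25 (2012); Amer. J. Math. 138 (2016); Duke Math. J. 165 (2016).
- [DZZ] Y. Deng, Y. Zhang, Z. Zhao, *Sharp bilinear eigenfunction estimate, anisotropic Strichartz estimate, and energy-critical NLS*, arXiv:2509.09565.
- [HP] Z. Hani, B. Pausader, Comm. Pure Appl. Math. 67 (2014).
- [IT] M. Ifrim, D. Tataru, Forum Math. Pi 11 (2023).
- [K] B. Kwak, *Global well-posedness of the energy-critical nonlinear Schrödinger equations on $\mathbb T^d$*, arXiv:2411.18163.
- [KM] C. Kenig, F. Merle, Invent. Math. 166 (2006).
- [KPV] C. Kenig, G. Ponce, L. Vega, Indiana Univ. Math. J. 40 (1991).
- [KT] M. Keel, T. Tao, Amer. J. Math. 120 (1998).
- [L] Y. Luo, *Critical scattering for the nonlinear Schrödinger equation on waveguide manifolds*, arXiv:2506.00442.
- [MV] F. Merle, L. Vega, Int. Math. Res. Not. (1998).
- [N] *A new proof of global well-posedness for the mass-critical nonlinear Schrödinger equation and its extension to Hamiltonian systems*, arXiv:2611.41180.
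- [O] T. Ozawa, Calc. Var. Partial Differential Equations 25 (2006).
- [PV] F. Planchon, L. Vega, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [RV] E. Ryckman, M. Visan, Amer. J. Math. 129 (2007).
- [TV1] N. Tzvetkov, N. Visciglia, Comm. Partial Differential Equations 37 (2012).
- [TV2] N. Tzvetkov, N. Visciglia, Rev. Mat. Iberoam. 32 (2016).
- [TVZ] T. Tao, M. Visan, X. Zhang, Forum Math. 20 (2008).
- [V] M. Visan, Duke Math. J. 138 (2007).
- [YZ1] K. Yang, L. Zhao, arXiv:1704.08976.
- [YZ2] K. Yang, Z. Zhao, arXiv:2207.01185.
- [Z1] Z. Zhao, J. Hyperbolic Differ. Equ. 16 (2019).
- [Z2] Z. Zhao, J. Differential Equations 275 (2021).
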